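\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem*{main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\free}{\mathbf F_r}
\newcommand{\burn}[1]{\mathbf B_r(#1)}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title{Generators for the automorphism groups\\ of free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
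We give explicit generators for the automorphism group of the free Burnside group of any finite rank $r$, when the exponent is odd and large in terms of $r$. They are the Nielsen transformations, the power maps, and two families of automorphisms defined by a square root.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\free$ be the free group on $x_1,\dots,x_r$, with $r\geq2$, and let $\burn n=\free/\free^n$ be the free Burnside group of exponent $n$. By the theorem of P.S.~Novikov and S.I.~Adian \cite{NA68}, it is infinite when $n$ is odd and large. J.~Nielsen found generators for $\Aut(\free)$ in \cite{Nie24}. In 1982, A.Yu.~Ol'shanski\u\i\ asked for a description of the automorphisms of $\burn n$ for large odd $n$ \cite[Problem 8.53(a)]{Kou}.

Most of what is known concerns the automorphisms that come from $\free$. E.A.~Cherepanov showed that some of them have infinite order \cite{Che05}. R.~Coulon used them to embed free and free abelian groups in $\Out(\burn n)$ \cite{Cou13}. With A.~Hilion, he proved that an outer automorphism of $\free$ keeps infinite order for large odd $n$ exactly when it grows exponentially \cite{CH17}. Concerning the whole group, V.S.~Atabekyan proved that $\Aut(\burn n)$ is complete \cite{Ata13}.

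The closest work is that of R.~Coulon and Z.~Sela \cite{CS21}. They prove that $\Aut(\Gamma)\to\Aut(\Gamma/\Gamma^n)$ is onto for large odd $n$ if $\Gamma$ is a non-elementary torsion-free hyperbolic group which is freely indecomposable and has no essential root splitting. They single out the extraction of roots in periodic groups as a major difficulty. For a free group their conclusion is false: the automorphism $x_1\mapsto x_1^2$ of $\burn n$ does not lift.

In this paper we determine which automorphisms have to be added. As $n$ is odd, every $g\in\burn n$ has a unique square root $\sqrt g=g^{(n+1)/2}$.

\begin{main}[see Th.~\ref{main}]
Let $r\geq 2$. There is an integer $n_0$ such that for every odd $n\geq n_0$ the group $\Aut(\burn n)$ is generated by the following automorphisms. The generators that are not mentioned are fixed.
\begin{itemize}
\item[\rm(N)] The Nielsen transformations.
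\item[\rm(P)] The power maps $x_i\mapsto x_i^k$, with $k$ prime to $n$.
\item[\rm(S1)] The maps $x_j\mapsto \sqrt{uv}\;x_j\,\sqrt{uv}^{\,-1}$ for all $j>s$, where $1\leq s<r$, $u\in\langle x_1,\dots,x_s\rangle$ and $v\in\langle x_{s+1},\dots,x_r\rangle$.
\item[\rm(S2)] The maps $x_r\mapsto\sqrt{uv}\;x_r$, where $u\in A=\langle x_1,\dots,x_{r-1}\rangle$ and $v\in x_rAx_r^{-1}$.
\end{itemize}
\end{main}

This answers Ol'shanski\u\i's question in every rank, with no condition on the prime divisors of $n$. Our bound $n_0$ depends on $r$, and we do not know whether this is necessary. We call the maps (S1) and (S2) \emph{slides}. The group $\langle u,v,z\mid z^2=uv\rangle$ is the fundamental group of a projective plane with two holes, and these formulas come from sliding one hole through the crosscap (compare \cite{Kor02}).

\medskip
Let us describe the proof. T.~Delzant and M.~Gromov approximate $\burn n$ by groups acting on uniformly hyperbolic spaces \cite{DG08}. We lift a given basis of $\burn n$ to these groups. Its elements may have very different lengths, so we treat them scale by scale. Assume that the short ones already generate quasi-convex subgroups with bounded overlaps. After Nielsen transformations, the elements of the next scale generate with them a quasi-convex free product $W$. If $W$ has a long overlap with one of its translates, then some $h\in W$ has a root $z$ outside $W$. The main point is a counting argument which leaves two possibilities. Either $h$ is primitive, and a power map applies, or $z^2=h$ and $h$ crosses a long edge exactly twice, in which case our moves shorten $z$. Once all the scales have been treated, the lifted basis generates a free product which is the whole approximating group. This can only happen at the very beginning of the approximation.

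Several ingredients are adapted from earlier work. Folding a graph of minimal volume is the method of G.~Arzhantseva and A.Yu.~Ol'shanski\u\i\ \cite{AO96} and of I.~Kapovich and R.~Weidmann \cite{KW04}. The way we push quasi-convex subgroups through a quotient is modelled on \cite{AGM09}. Cones of arbitrarily large radius, and a description of elliptic elements like Lemma~\ref{thin}, are used in \cite{CS21}. The counting argument is a coarse relative of the inequalities of \cite{DH91} and \cite{GLP94}.

\paragraph{Outline of the paper.}
Section~\ref{s1} studies the generators and gives a consequence of the theorem. Section~\ref{s2} recalls the small cancellation construction. In Section~\ref{s3} we follow a part of a basis through this construction. Section~\ref{s4} deals with roots and ends with an induction lemma (Lemma~\ref{induction}), from which we deduce the main theorem in Section~\ref{s5}.

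\section{Automorphisms of Burnside groups}\label{s1}

Throughout the paper $r\geq2$ is fixed, $n$ is odd and $B=\burn n$. A \emph{basis} of $B$ is the image of $(x_1,\dots,x_r)$ under an automorphism.

\subsection{Elementary moves}

In any group,
\begin{equation}\label{slide}
z^2=uv\quad\Longrightarrow\quad (u^{-1}z)^2=u^{-1}\cdot zvz^{-1}.
\end{equation}

\begin{lemm}
The slides are automorphisms of $B$.
\end{lemm}

\begin{proof}
Let $\sigma$ be a slide, $z=\sqrt{uv}$ and $c=\sqrt{u^{-1}v}$. Then $\sigma(u)=u$ and $\sigma(v)=zvz^{-1}$, so $\sigma(uc)=z$ by \eqref{slide}. Define $\sigma'$ by the same formula as $\sigma$, with $(uc)^{-1}$ in place of $z$. Since $v=uc^2$, we have $\sigma'(uv)=(uc)^2$, that is $\sigma'(z)=uc$. It follows that $\sigma\sigma'$ and $\sigma'\sigma$ fix every generator.
\end{proof}

The formulas (N), (P), (S1) and (S2) can be applied to any basis, and produce another one. We call these operations \emph{moves}. Two bases are \emph{equivalent} if they are related by a sequence of moves and their inverses. The main theorem says that all bases are equivalent. We will need the following composite move, which comes from a Dehn twist on a Klein bottle with one hole.

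\begin{lemm}\label{klein}
Let $t,u,z$ be elements of a group with $z^2=t^2u$. Put $s=t^{-1}z$, $t_j=s^jt$ and $z_j=s^jz$. Then $z_j=t_js$ and $z_j^2=t_j^2u$ for all $j\in\Z$. If $(y_1,\dots,y_{r-1},t)$ is a basis of $B$ and $u\in\langle y_1,\dots,y_{r-1}\rangle$, then $(y_1,\dots,y_{r-1},t_j)$ is an equivalent basis.
\end{lemm}

\begin{proof}
The relation reads $sts=tu$. Multiplying on the left by $s^j$ gives $st_js=t_ju$. Hence $z_j^2=t_j^2u$ and $t_{j-1}=z_ju^{-1}$. In $B$ we get $t_{j-1}=\sqrt{t_j^2u}\;u^{-1}$, which is a composition of moves (N) and (P).
\end{proof}

\subsection{Changing the exponent}

\begin{coro}
Let $n\geq n_0$ be odd and let $m$ be an odd multiple of $n$. The natural map $\Aut(\burn m)\to\Aut(\burn n)$ is onto.
\end{coro}

\begin{proof}
Every unit modulo $n$ lifts to a unit modulo $m$, and the projection commutes with square roots. Thus every generator of the main theorem lifts.
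\end{proof}

\section{Small cancellation theory}\label{s2}

The letter $C$ and the symbol $O(\cdot)$ stand for constants that depend only on $r$.

\subsection{Hyperbolic spaces}

All our spaces are $\delta$-hyperbolic length spaces, for the absolute constant $\delta\geq1$ of Theorem~\ref{sc}. In a space that is not geodesic, ``geodesic'' means a path of almost minimal length. We write $|x-y|$ for the distance, $(x,y)_p$ for the Gromov product and $Z^{+t}$ for the $t$-neighbourhood of $Z$. The translation length and the stable translation length of an isometry satisfy $[g]=[g]^\infty+O(1)$. If $g$ is elliptic, $\Fix(g)$ is the set of points that it moves by at most $100\delta$; this set is $O(1)$-quasi-convex. An \emph{axis} of a loxodromic isometry is a geodesic between its fixed points at infinity. We keep the word \emph{hyperbolic} for isometries of trees.

We use the following standard facts freely (see \cite{CDP90,Cou14}). Here $Z$ and $Z'$ are $\alpha$-quasi-convex and $\alpha\geq\delta$.
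\begin{itemize}
\item We have $|gx-x|=[g]+2d(x,Y)+O(1)$, where $Y$ is an axis of $g$ or $\Fix(g)$. If $\gamma$ is an axis, $g^i\gamma(t)$ is $O(1)$-close to $\gamma(t+i[g]^\infty)$ for all $i$.
\item If $gZ=Z$, then $Z^{+O(\alpha)}$ contains the axis of $g$, or meets $\Fix(g)$.
\item If $p,p'$ are projections of $q,q'$ on $Z$, then either $|p-p'|=O(\alpha)$, or $q,p,p',q'$ lie in this order within $O(\alpha)$ of a geodesic.
\item $\diam(Z^{+t}\cap Z'^{+t})\leq\diam(Z^{+\alpha+10\delta}\cap Z'^{+\alpha+10\delta})+2t+20\delta$.
\item Local quasi-geodesics are quasi-geodesics, if the local scale is large enough.
\end{itemize}

\subsection{Small cancellation theorem}

Let $G_0$ be a group with a non-elementary action on a simplicial tree $X_0$ whose edges have length $\ell_0$. We assume that the edge stabilizers are trivial and that the vertex stabilizers satisfy the law $x^n=1$. A \emph{stage} is a pair $(G,X)$ obtained from $(G_0,X_0)$ by finitely many steps of the following kind. Below, $L\geq1000\delta$ and $\rho_0$ are absolute constants.

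\paragraph{Step of parameter $\rho$.}
Let $R$ be the set of loxodromic $w\in G$ that are not proper powers and satisfy $[w]\leq L$. Let $K$ be the subgroup generated by their $n$-th powers, and $\bar G=G/K$. Let $Y_w$ be the cylinder of $w$, an invariant $O(1)$-neighbourhood of its axis. Divide the metric of $X$ by $\rho$, and attach along each $Y_w$ a cone of radius $\rho$, with metric
\[
\cosh|(y,t)-(y',t')|=\cosh t\cosh t'-\sinh t\sinh t'\cos\min\Big\{\pi,\frac{|y-y'|_{Y_w}}{\rho\sinh\rho}\Big\}.
\]
We obtain a space $\dot X$. The new stage is $(\bar G,\bar X)$, where $\bar X=\dot X/K$.

We require the successive parameters to be non-decreasing and at least $\max\{\rho_0,1/\ell_0\}$. The \emph{parameter} of a stage is the last one used, or this lower bound for $(G_0,X_0)$. A point of $\bar X$ is \emph{thick} if it lies in the image of $X$. All points of $X_0$ are thick.

\begin{theo}[{\cite{DG08}, \cite{Cou14}, \cite{Cou16}}]\label{sc}
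If $n$ is odd and large in terms of the largest parameter, any number of steps can be performed, and the following hold.
\begin{enumerate}
\item The spaces $\dot X$ and $\bar X$ are $\delta$-hyperbolic. An element of $\bar G$ is either elliptic, of order dividing $n$, or loxodromic, with infinite cyclic centralizer. The stabilizer of $Y_w$ is $\langle w\rangle$, and that of the corresponding apex of $\bar X$ is $\langle w\rangle/\langle w^n\rangle$.
\item For $x,y\in X$ we have $|x-y|_{\dot X}\leq|x-y|_X/\rho$. If $|x-y|_{\dot X}<2\rho$, then $|x-y|_X/\rho\leq\pi\sinh(|x-y|_{\dot X}/2)$.
\item A non-trivial element of $K$ moves each point of $X$ by at least $\rho/5$ in $\dot X$. The map $\dot X\to\bar X$ is isometric on each ball of radius $\rho/20$ whose centre is at distance at least $\rho/10$ from the apices. If $c$ is the apex over $Y_w$, it induces an isometry from $B(c,\rho/2)/\langle w^n\rangle$ onto its image.
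\item Let $\bar Z\subset\bar X$ be $\rho/10$-quasi-convex and at distance at least $\rho/2$ from the apices. It is the isometric image of some $Z\subset\dot X$ such that $\Stab(Z)\to\Stab(\bar Z)$ is an isomorphism. An element of $\bar G$ that moves all points of $\bar Z$ by at most $\rho/10$ has a preimage that moves the corresponding points of $Z$ by the same amounts.
\item Assume that $X_0$ is the Cayley tree of $G_0=\free$. Then $\bar X$ is proper and geodesic, and the action is proper and cocompact. If $|p-q|\geq C(\varepsilon+1)$, the elements that move both $p$ and $q$ by at most $\varepsilon$ generate a cyclic group.
\end{enumerate}
\end{theo}

\paragraph{Remark.}
The references tie the rescaling factor to $n$, whereas we take $1/\rho$. This is harmless. Their small cancellation theorem holds for every radius $\rho\geq\rho_0$, provided that the hyperbolicity constant and the overlaps of the cylinders are below absolute thresholds and the relations have length at least $8\pi\sinh\rho$. The invariant $A$ which controls the overlaps satisfies $A(\bar G,\bar X)\leq A(G,X)/\rho+O(1)$, so it stays bounded. The injectivity radius is bounded below in terms of $\rho$. The last assertion of (v) is the bound on $A$, combined with the fact that elementary subgroups are cyclic. We will enlarge $\rho_0$ when needed.

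\subsection{Injectivity radius and fixed points}

A \emph{rotation} is a non-trivial element of $\bar G$ that fixes an apex $c$. As $n$ is large, one of its powers turns the cone by an angle at least $\pi$, and hence moves every point $x$ by $2|x-c|-O(1)$. In particular $c$ is unique. An element that does not fix $c$ moves a point at depth $t$ in the cone of $c$ by at least $2t$.

\begin{lemm}\label{thin}
Assume that $X_0$ is the Cayley tree of $\free$. After a step of parameter $\rho$, every loxodromic element satisfies $[\bar g]^\infty\geq1/C\rho$. If $\bar g\neq1$ is elliptic, then either $\diam\Fix(\bar g)=O(1)$, or $\bar g$ is a rotation about an apex $c$ and $\Fix(\bar g)\subset B(c,\rho+O(1))$. In both cases $\diam\Fix(\bar g)\leq3\rho$.
\end{lemm}

\begin{proof}
By induction the last assertion holds in $(G,X)$. Suppose that $\bar g$ fixes no apex and $[\bar g]^\infty\leq1$. Let $\bar Z$ be $\Fix(\bar g)$ or the cylinder of $\bar g$. Its points are moved by $O(1)$, so they are $O(1)$-close to thick points. By Theorem~\ref{sc}(iv), $\bar Z$ lifts to $Z$ and $\bar g$ lifts to an element $g\in\Stab(Z)$ of the same order.

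If $g$ is elliptic, it moves the points of $X$ near $Z$ by $O(\rho)$ in $X$, by Theorem~\ref{sc}(ii). These points are thus within $O(\rho)$ of $\Fix(g)$ in $X$, and $\diam Z=O(1)$. If $g$ is loxodromic, it is not a power of an element of $R$, so $[g]^\infty\geq1$ in $X$. For $m=\lfloor1/[\bar g]^\infty\rfloor$, the element $g^m$ moves the points of $Z$ by $O(1)$. Hence $m=O(\rho)$.

Let now $\bar g$ be a rotation about $c$ and let $x\in\Fix(\bar g)$ lie outside the cone of $c$. Apply Theorem~\ref{sc}(iv) to the part of $[c,x]$ outside $B(c,\rho/2)$. The resulting lift $g$ almost fixes a point deep in a cone, so it is a non-trivial power of the corresponding $w\in R$. It also almost fixes the lift of $x$. By Theorem~\ref{sc}(ii) this lift is $O(1)$-close to $Y_w$ in $\dot X$.
\end{proof}

\begin{lemm}\label{ball}
Let $(G,X)$ be a stage of parameter $\rho$. If the step of parameter $\rho'\geq\rho$ is repeated indefinitely, the direct limit is $G_0/G_0^n$. If $n$ is large in terms of $\rho$ and $M$, a non-trivial element of $G$ that moves some point by at most $M$ is non-trivial in $G_0/G_0^n$.
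\end{lemm}

\begin{proof}
Each step kills only $n$-th powers and divides lengths by at least $\rho'$. Hence every element eventually becomes elliptic, which proves the first assertion. For the second, take $\rho'\geq M$ and apply Theorem~\ref{sc}(iii) at each step.
\end{proof}

\subsection{Short words in periodic free products}

\begin{lemm}\label{words}
Let $P$ act on a tree $T$ as $G_0$ does on $X_0$, with edges of length $1$. Let $h\in P$ be hyperbolic with $[h]\leq M$, and let $o$ be a vertex of its axis. If $n$ is large in terms of $M$, the following hold.
\begin{enumerate}
\item If $[h']\leq M$ and $h,h'$ are conjugate in $P/P^n$, they are conjugate in $P$.
\item Assume that $h$ is not a proper power. Then $h$ has order $n$ in $P/P^n$. Moreover $h^{a_1}g_1\cdots h^{a_p}g_p\neq1$ in $P/P^n$ whenever $1\leq p\leq M$, $n/M\leq|a_j|\leq n/2$, $|g_jo-o|\leq M$, and $g_j\notin\langle h\rangle$ for $j<p$.
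\end{enumerate}
\end{lemm}

\begin{proof}
Rescale the edges to length $1/M$ and repeat the step of a fixed parameter $\rho$. Let $(P_1,T_1)$ be the first stage obtained. The element $h$ is a rotation of $T_1$.

(ii) The first assertion follows from Theorem~\ref{sc}(i) and Lemma~\ref{ball}. Represent the word by a path in $\dot T$ starting at $o$, in which each $h^{a_j}$ goes radially through an apex and each $g_j$ has length at most $1$. Consecutive apices are distinct, hence at least $2\rho$ apart. The angles at the apices exceed $\pi$, even modulo $h^n$. By Theorem~\ref{sc}(iii) the image of the path in $T_1$ is a $\rho/100$-local $(1,1)$-quasi-geodesic. Its length is between $2\rho$ and $3\rho M$. So the word is non-trivial in $P_1$, and Lemma~\ref{ball} applies.

(i) We first check that, at any step, two non-trivial elliptic elements $u,u'\in G$ with the same image $\bar u$ are conjugate. Let $x,x'\in X$ be almost fixed by $\langle u\rangle$ and $\langle u'\rangle$. All powers of $\bar u$ almost fix a thick point, so $\bar u$ is not a rotation. It moves the points of $[\bar x,\bar x']$ by $O(1)$, so this geodesic stays far from the apices. Lift it to a path from $x$ to $kx'$, with $k\in K$. By Theorem~\ref{sc}(iv), some lift of $\bar u$ almost fixes both ends. By Theorem~\ref{sc}(iii) it equals both $u$ and $ku'k^{-1}$.

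Since $h$ and $h'$ are elliptic in $P_1$, they are therefore conjugate in $P_1$. So $h'$ is a rotation too, and it cannot be elliptic in $T$. The two apices are in the same orbit. After a conjugation in $P$ we may thus write $h=w^a$ and $h'=w^b$ with $w\in R$ and $|a|,|b|\leq M$. A conjugating element of $P_1$ fixes the apex of $w$, whose stabilizer is abelian. Hence $a\equiv b\pmod n$, and $a=b$.
\end{proof}

\section{Partial bases}\label{s3}

From now on $X_0$ is the Cayley tree of $G_0=\free$. We fix an equivalence class $\mathfrak B$ of bases of $B$.

\subsection{Systems and their systole}

Let $(G,X)$ be a stage. A \emph{frame} is an $r$-tuple of elements of $G$ whose image belongs to $\mathfrak B$. A \emph{system} $\cV$ is a family of non-empty tuples, its \emph{blocks}, which become disjoint subtuples of a frame after each has been conjugated. Such a frame is \emph{adapted} to $\cV$, and its other entries are its \emph{free letters}. The \emph{complexity} of $\cV$ is twice the total number of entries of the blocks, minus the number of blocks. It is at most $2r-1$, with equality when there is a single block of $r$ entries. We then say that $\cV$ is \emph{full}.

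An \emph{extension} of $\cV$ is a system of larger complexity, obtained from an adapted frame by grouping all the conjugated blocks of $\cV$ and some free letters into new blocks. An extension of an extension of $\cV$ is an extension of $\cV$. A system has \emph{size} at most $M$ if, for each block, some point of $X$ is moved by at most $M$ by all its entries.

\begin{defi}
A system is \emph{$(\alpha,\beta)$-settled} if each block $U$, generating a subgroup $V$, comes with a $V$-invariant $\alpha$-quasi-convex set $Z\subset X$ and a base point $x\in Z$ such that the following hold.
\begin{enumerate}
\item The entries of $U$ move $x$ by at most $\beta$, and $Z\subset(Vx)^{+\beta}$.
\item Call \emph{sheets} the sets $gZ$, indexed by the pairs formed by a block and a coset $gV$. Two sheets $Z',Z''$ with distinct indices satisfy $\diam(Z'^{+t}\cap Z''^{+t})\leq\alpha+2t$ for all $t\geq0$.
\end{enumerate}
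\end{defi}

To a conjugated block $gUg^{-1}$ we attach the sheet $gZ$.

\begin{defi}
Let $\cV$ be settled and not full. Its \emph{systole} $\sys\cV$ is the infimum, over all adapted frames, of the numbers
\[
d(Z,Z'),\qquad d(Z,tZ),\qquad [t],
\]
where $Z,Z'$ are the sheets of distinct conjugated blocks of the frame and $t$ is a free letter.
\end{defi}

\begin{lemm}\label{small}
An $(\alpha,\beta)$-settled system $\cV$ which is not full has an extension of size $O(\sys\cV+\beta+1)$.
\end{lemm}

\begin{proof}
Take a frame which almost realizes the systole. In the first case, conjugate each of the two blocks by an element of its own subgroup to bring the base points close, and merge them. In the second case, replace $t$ by a suitable element of $VtV$ and add it to the block. In the third case, make $t$ a new block.
\end{proof}

\subsection{Effect of a small cancellation step}

\begin{prop}\label{persist}
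There is a constant $\alpha_0$, with $\delta\leq\alpha_0\leq\rho_0$, having the following property. Let $\cV$ be $(\rho,2\rho)$-settled in $(G,X)$. After a step of parameter $\rho$, its image $\bar\cV$ is $(\alpha_0,2\rho)$-settled, with the images of the base points as base points. Moreover:
\begin{enumerate}
\item a sheet which comes within $\rho/2$ of an apex contains the cone of this apex;
\item if $g\in G$ moves the base point of $V$ by at most $\rho$ and $\bar g\in\bar V$, then $g\in V$;
\item if $\cV$ is not full, then $\sys\bar\cV\leq\sys\cV/\rho$, and $\sys\bar\cV<\rho/10$ implies $\sys\cV\leq e^\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
The constants below do not depend on $\rho$, so we may assume that $\rho_0$ is much larger than all of them.

\emph{Sheets in $\dot X$.} In the rescaled space $X/\rho$, the set $Z$ is $1$-quasi-convex. Let $w\in R$. If $w\in V$, then $Y_w\subset Z^{+O(1)}$. Otherwise the projection of $Y_w$ on $Z$ has diameter $O(1)$, since a long projection would give a long overlap between $Z$ and $wZ$. Let $\dot Z$ be the union of $Z$ and the cones over the $Y_w$ with $w\in V$.

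Define a map $\dot X\to\dot Z$ as follows. It is the identity on $\dot Z$ and the projection to $Z$ on the rest of $X$. It sends any other cone to a point of the projection of its base. By Theorem~\ref{sc}(ii), points at distance at most $1$ have images at distance $O(1)$. Hence a shortest chain in $\dot Z$ with steps $O(1)$ is a uniform quasi-geodesic, and $\dot Z$ is $O(1)$-quasi-convex. Another sheet $\dot Z'$ shares no cone with $\dot Z$, and its image under our map has diameter $O(1)$. Therefore $\diam(\dot Z^{+t}\cap\dot Z'^{+t})=O(t+1)$.

\emph{Claim. If $k\in K$ and $d(\dot Z,k\dot Z)\leq\rho/10$, then $k\in V$.} Put $K_V=K\cap V$. We may assume that $k$ minimizes $|kx-x|_{\dot X}$ in $K_VkK_V$, up to an error $1$. The geodesic $[x,kx]$ lies within $\rho/10+O(1)$ of $\dot Z\cup k\dot Z$. So an apex within $\rho/2$ of it belongs to $\dot Z$ or to $k\dot Z$. In both cases the corresponding $w$ satisfies $\langle w^n\rangle k\subset K_VkK_V$. Hence turning the end of the geodesic by a power of $w^n$ does not create a shortcut. By Theorem~\ref{sc}(iii), the image of $[x,kx]$ in $\bar X$ is a $\rho/100$-local $(1,O(1))$-quasi-geodesic. As it is closed, its length is $O(1)$. Thus $k=1$, which proves the claim.

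\emph{Sheets in $\bar X$.} Let $\bar Z$ be the image of $\dot Z$. Property (i) is clear, and $\bar Z$ lies within $\rho+O(1)$ of $\bar V\bar x$. Take two points $O(1)$-close to $\bar Z$ and at most $\rho/20$ apart, and lift them to points at almost the same distance. By the claim, the lifts are close to one and the same translate of $\dot Z$. Hence the geodesics of length at most $\rho/20$ with ends in $\bar Z$ lie in $\bar Z^{+D}$, where $D=O(1)$.

It follows that every geodesic with ends in $\bar Z$ lies in $\bar Z^{+D+10\delta}$. Indeed, join its ends by a chain in $\bar Z$ with steps $O(1)$ and argue by induction on the number of steps. The induction hypothesis gives a bound $D+O(1)$. Each point of the geodesic is then $10\delta$-close to a geodesic of length $O(1)$ with ends in $\bar Z$, which restores the bound. Finally, if two distinct sheets of $\bar X$ had a long overlap, a part of it of length at most $\rho/20$ would lift to an overlap of distinct sheets of $\dot X$. So $\bar\cV$ is $(\alpha_0,2\rho)$-settled.

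For (ii), write $g=vk$ with $v\in V$ and $k\in K$. Then $kx$ is within $1$ of $v^{-1}x$, and the claim gives $k\in V$.

The first part of (iii) follows from Theorem~\ref{sc}(ii). Assume that $\sys\bar\cV<\rho/10$. Any lifts of the free letters and of the conjugating elements of a frame adapted to $\bar\cV$ give a frame adapted to $\cV$. If the systole comes from two sheets, choose lifts such that $d(\dot Z,\dot Z')<\rho/10$. As they share no cone, Theorem~\ref{sc}(ii) gives $d_X(Z,Z')\leq e^\rho$. Otherwise a free letter $\bar t$ moves a point by less than $\rho/10$. If this point is within $\rho/10$ of a thick point, some lift $t$ satisfies $[t]\leq e^\rho$. If not, $\bar t\in\langle\bar w\rangle$ for some $w\in R$. Since $\bar t$ has order $n$ in $B$, it generates $\langle\bar w\rangle$. A power map replaces $\bar t$ by $\bar w$, and $[w]\leq L$.
\end{proof}

\section{Extracting roots}\label{s4}

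Put $d=2\cdot21^{2r}$. In this section $(G,X)$ is a stage of parameter $\rho$, and $\cV$ is an $(\alpha,\beta)$-settled system, not full, of systole $\mu$. We assume that
\begin{equation}\label{standing}
\alpha\geq\alpha_0,\qquad\mu\geq\alpha^4,\qquad\max\{\beta,\rho\}\leq20\mu,
\end{equation}
and that we are in one of the following situations:
\begin{itemize}
\item[(I)] $\rho\leq\alpha$;
\item[(II)] $\alpha=\alpha_0$ and the sheets of $\cV$ are those given by Proposition~\ref{persist}.
\end{itemize}
We also assume that $\mu\geq\mu_0$, a large constant depending only on $r$, and that $n$ is large in terms of $\mu$. A quantity is \emph{bounded} if it is bounded in terms of $r$ and $\mu$.

\subsection{Elements that almost fix a segment}

\begin{lemm}\label{geom}
\begin{enumerate}
\item Let $V$ be the subgroup of a block, $Z$ its sheet and $v\in V\setminus\{1\}$. Then $d(y,Z)\leq|vy-y|+O(\alpha)$ for all $y\in X$.
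\item Let $\varepsilon=O(\alpha)$ and $|p-q|\geq C(\varepsilon+\alpha)$, where $p$ is $O(\alpha)$-close to a thick point. Only $O(\mu^2)$ elements move both $p$ and $q$ by at most $\varepsilon$.
\item Let $z$ be loxodromic and let $p,q$ be points of its axis at distance $\ell$, with $C\alpha\leq\ell\leq[z]^\infty$. If $s\neq1$ moves $p$ and $q$ by at most $\ell/100$, then $[s^jz]\leq[z]^\infty-\ell/2$ for some $j\in\Z$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Lemma~\ref{thin}, a non-trivial elliptic element $s$ satisfies $\diam\Fix(s)=O(\alpha)$, unless we are in situation (II) and $s$ is a rotation.

(i) Only the case of such a rotation is not standard. A power of $v$ turns by an angle at least $\pi$, so its apex is $O(\alpha)$-close to $Z$. By Proposition~\ref{persist}(i) the cone lies in $Z$. Hence $\Fix(v)\subset Z^{+O(1)}$.

(ii) These elements generate a cyclic group. If it is infinite, Lemma~\ref{thin} bounds their number by $O(\alpha\rho)$. If it is finite and non-trivial, we are in situation (II) and it fixes the apex of some $w$. Then $p$ is $O(1)$-close to the boundary of the cone, and $\varepsilon=O(1)$. By the formula for the metric, our elements are of the form $w^m$ with $|m|[w]^\infty=O(\rho)$, where $[w]^\infty\geq1/C\rho$ is measured at the previous stage. This leaves $O(\rho^2)$ elements.

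(iii) We may assume that $p,q,zp$ come in this order. If $s$ is loxodromic, $p$ and $q$ are within $\ell/100+O(1)$ of its axis. So $|s^jq-p|\leq\ell/10$ for some $j$, and
\[
|s^jzp-p|\leq|zp-q|+\ell/10\leq[z]^\infty-\ell/2.
\]
Otherwise $s$ is a rotation about an apex $c$. By Lemma~\ref{thin} and the formula for the metric, $\Fix(s)$ is at Hausdorff distance $O(1)$ from a ball $B(c,t)$ with $t\leq\rho$. The points $p,q$ are within $t+\ell/100+O(1)$ of $c$, so the axis of $z$ passes within $t-\ell/3$ of $c$. Thus $|zc-c|\leq[z]^\infty+2t-2\ell/3+O(1)$. A suitable power of $s$ brings $[c,zc]$ to a direction whose angle with $[c,z^{-1}c]$ is at most the angle of $s$. For this power, $(z^{-1}c,s^jzc)_c\geq t-O(1)$. We conclude by applying to $g=s^jz$ the formula
\[
[g]=\max\{0,\,|gc-c|-2(g^{-1}c,gc)_c\}+O(1).\qedhere
\]
\end{proof}

\subsection{Folding}

\begin{lemm}\label{fold}
Let $W$ be the subgroup generated by a block of an extension of $\cV$. Then $W$ is the free product of the subgroups $V_i$ of the blocks of $\cV$ that it contains, and of the free group on its free letters. It acts minimally on a tree $S$ with trivial edge stabilizers and at most $3r$ orbits of edges, whose non-trivial vertex stabilizers are the conjugates of the $V_i$.

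One can attach equivariantly a set $Z_a$ to each vertex $a$, and a geodesic $\sigma_e$ from $Z_a$ to $Z_b$ to each edge $e=[a,b]$. The set $Z_a$ is a point if $\Stab(a)=1$, and the sheet of $\Stab(a)$ otherwise. Writing $|e|$ for the length of $\sigma_e$, the following hold.
\begin{enumerate}
\item Let $e_1,\dots,e_m$ be a reduced path from $a$ to $b$, $x\in Z_a$ and $y\in Z_b$. Up to errors $O(\alpha)$, the segments $\sigma_{e_1},\dots,\sigma_{e_m}$ lie on $[x,y]$, disjointly and in this order.
\item A reduced path of $6r+1$ edges contains an edge of length at least $\mu/4r$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $H$ be the abstract free product. It acts on $X$ through $W$. Consider all cocompact $H$-trees with the required stabilizers, and all equivariant families $(Z_a)$ as above. Choose each $\sigma_e$ of minimal length up to $1$. The \emph{volume} is the sum of the lengths of the edges of the quotient graph. Removing the vertices of valence at most two with trivial stabilizer leaves at most $3r$ edges and does not increase the distances summed (we keep one vertex if the graph is a circle). Take such a tree with volume minimal up to $O(1)$.

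Any decomposition of $H$ into conjugates of the $V_i$ and infinite cyclic factors is obtained from the given one by Nielsen moves on the block \cite{FR40}. So it is part of an adapted frame. By the definition of the systole, the edges shorter than $\mu/4r$ therefore form a forest in the quotient graph, and each component of this forest has at most one vertex with non-trivial group. This gives (ii), for any choice of the tree.

Let $\lambda$ be a large constant. There is $\kappa\in[\alpha,\lambda^{3r}\alpha]$ such that no edge has length in $(\kappa,\lambda\kappa)$. Until $\lambda$ is fixed, the implied constants do not depend on it. Collapse each component of the forest of edges of length at most $\kappa$ to one of its vertices, namely the one with non-trivial group if there is one. The other lengths increase by $O(\kappa)$ at most. By minimality they also decrease by $O(\kappa)$ at most. Now the volume is minimal up to $O(\kappa)$, and all edges have length at least $(\lambda-O(1))\kappa$.

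Let $e\neq e'$ be edges issuing from $a$, with $\sigma_e=[p,q]$ and $\sigma_{e'}=[p',q']$. We claim that $q,p,p',q'$ lie in this order within $O(\kappa)$ of a geodesic. As $p,p'$ are almost projections on $Z_a$, we may assume that $|p-p'|=O(\alpha)$. Let $t=\min\{(q,q')_p,|e|/3,|e'|/3\}$. The points $y=\sigma_e(t)$ and $y'=\sigma_{e'}(t)$ are $O(\alpha)$-close. If $e'=ve$ with $v\in\Stab(a)$, Lemma~\ref{geom}(i) gives $t=O(\alpha)$. Otherwise fold the initial parts of $e$ and $e'$ equivariantly, and send the new vertex to $y$. The volume drops by $t-O(\alpha)$, so $t=O(\kappa)$. If $\lambda$ is large, $t$ must be the Gromov product, and the claim follows.

Fix $\lambda$ large enough. Along a reduced path, the midpoints of the $\sigma_e$ form a chain whose steps are much longer than its Gromov products, which are $O(\kappa)=O(\alpha)$. This proves (i). In particular the hyperbolic elements of $H$ are loxodromic in $X$, so $H\to W$ is an isomorphism.
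\end{proof}

Thus a geodesic $[x,y]$ as in (i) is subdivided into \emph{intervals}. Along each of them it either follows a segment $\sigma_e$ or stays in a sheet of $\cV$, up to $O(\alpha)$. By (ii), a subsegment of length $\mu$ meets $O(1)$ intervals. The same applies to the axis in $X$ of a hyperbolic element $h\in W$. A \emph{period} of $h$ is a fundamental segment of its axis in $S$. It projects to a loop in the graph $S/W$.

The next lemma is where we use that a frame maps to a \emph{basis} of $B$.

\begin{lemm}\label{alg}
Let $W,W'$ be the subgroups of two blocks of an extension of $\cV$. Let $h\in W$ be hyperbolic in $S$, with $[h]\leq\mu^{5d}$ in $X$.
\begin{enumerate}
\item If $h'\in W'$ is conjugate to $h$ in $G$, then the two blocks coincide and $h'$ is conjugate to $h$ in $W$.
\item Assume that $h$ is not a proper power in $W$ and that $h=z^k$ with $z\in G$ and $k\geq2$. Then $z$ and $h$ generate the same subgroup of $B$. Fix a period of $h$. We have
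\[
z^{i_1}g_1\cdots z^{i_p}g_p\neq1
\]
whenever $1\leq p\leq\mu$, $0<|i_j|<k$, each $g_j\in W$ with $j<p$ sends an edge of the period to another one, and $g_p\in W$ sends a vertex of the period to a vertex of the period.
\end{enumerate}
\end{lemm}

\begin{proof}
Take a frame containing the blocks of the extension. Let $P$ be the free product of the images in $B$ of the subgroups of its $\cV$-blocks, and of the free group on its other entries. As the frame maps to a basis, $B=P/P^n$. Join the graphs $S/W$ of all the blocks by edges, add a loop for each remaining entry, and replace the vertex groups by their images in $B$. We obtain a $P$-tree $T$, a morphism $\pi\colon W\to P$ and an equivariant map $S\to T$.

A period of $h$ has a bounded number of edges. Two consecutive edges of the axis have the same image in $T$ only if they differ by an element of a vertex group which dies in $B$. Such an element moves a point of $X$ by at most $[h]+O(\alpha)$, so Lemma~\ref{ball} excludes it. Hence the axis of $h$ maps isomorphically onto the axis of $\pi(h)$.

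(i) The same holds for $h'$, unless it is elliptic in its tree. By Lemma~\ref{words}(i), $\pi(h)$ and $\pi(h')$ are conjugate in $P$. So $h'$ is hyperbolic, and the two axes have the same image in $T/P$; thus the blocks coincide. A conjugating element sends an edge of one axis to an edge of the other. As edge stabilizers are trivial, it equals $\pi(c)$, where $c\in W$ does the same in $S$. Then $h^{-1}ch'c^{-1}$ moves a point by a bounded amount and dies in $B$. It is trivial by Lemma~\ref{ball}.

(ii) Similarly, an $m$-th root of $\pi(h)$ in $P$ is of the form $\pi(c)$, where $c^mh^{-1}$ moves a point by a bounded amount and so is trivial. Hence $\pi(h)$ is not a proper power, and $h$ has order $n$ in $B$ by Lemma~\ref{words}(ii). Since $z^n=1$ in $B$, the two elements generate the same subgroup. Write $z^{i_j}=h^{a_j}$ in $B$, with $|a_j|\leq n/2$. Then $ka_j-i_j$ is a non-zero multiple of $n$, so $|a_j|\geq n/k-1$. The integer $k$ is bounded by Lemma~\ref{thin}. For $j<p$ we have $\pi(g_j)\notin\langle\pi(h)\rangle$, as distinct edges of a period lie in distinct orbits of $\langle\pi(h)\rangle$. We conclude with Lemma~\ref{words}(ii).
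\end{proof}

\subsection{Which elements have a root}

We use a well-known fact about graphs.

\begin{lemm}\label{moore}
Let $\varepsilon>0$. A finite graph with $N\geq1$ vertices and at least $(1+\varepsilon)N$ edges contains a connected subgraph of radius at most $1+\log N/\log(1+\varepsilon)$ whose fundamental group has rank at least two.
\end{lemm}

\begin{proof}
Pass to a minimal non-empty induced subgraph satisfying the inequality. In it, every set $A$ of vertices meets at least $(1+\varepsilon)|A|$ edges. Let $B_i$ be the balls about a vertex. If the subgraph induced on $B_{i+1}$ has rank at most one, it has at most $|B_{i+1}|$ edges, and it contains all the edges meeting $B_i$. So $|B_{i+1}|\geq(1+\varepsilon)|B_i|$.
\end{proof}

\begin{prop}\label{count}
Let $h=z^k$ be as in Lemma~\ref{alg}(ii), and $\tau=[z]^\infty$. Assume that the loop of $h$ crosses no edge of $S/W$ exactly once. Then $k=2$, and the loop crosses some edge of length at least $\tau/4r$ exactly twice.
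\end{prop}

\begin{proof}
Here $o(1)$ denotes a quantity that tends to $0$ with $1/\mu_0$. Let $\gamma$ be an axis of $z$. We may assume that $[0,k\tau]$ is subdivided into the intervals of a period of $h$. There are $O(k\tau/\mu)$ of them. Let $m_e\geq2$ be the multiplicities of the edges crossed by the loop, and $\Lambda$ the sum of their lengths. Then
\begin{equation}\label{upper}
2\Lambda\leq\sum m_e|e|\leq(1+o(1))k\tau .
\end{equation}

\emph{A finite graph.} Let $\eta=\tau/\lceil\tau\rceil$. A \emph{mark} is a point of $\eta\Z\cap[0,k\tau]$ at distance at least $\sqrt\mu$ from the ends of the intervals. There are $(1-o(1))k\tau/\eta$ marks. By Lemma~\ref{thin} this number is at most $\mu^{O(1)}$. Fix a representative of each orbit of edges and of vertices of $S$.

We define a graph $\Theta$ with one edge for each mark $t$. Write $t=t_0+i\tau$ with $0\leq t_0<\tau$ and $0\leq i<k$. One end of the edge is the \emph{inner} vertex $t_0$. The other end is an \emph{outer} vertex, of one of two kinds.
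\begin{itemize}
\item If the interval of $t$ follows $g\sigma_e$, where $g\in W$ and $e$ is a representative, it is a pair $(e,s)$ with $s\in\eta\Z\cap[0,|e|]$, such that $g\sigma_e(s)$ is $O(\alpha)$-close to $\gamma(t)$. We choose $t\mapsto s$ to be an isometry on each interval.
\item If the interval of $t$ stays in a sheet $gZ_a$, where $g\in W$ and $a$ is a representative, it is a new vertex used by $t$ only. We call it a \emph{leaf}.
\end{itemize}
We label the edge, oriented away from the inner vertex, by $z^{-i}g$. To each vertex we attach a \emph{window}, a geodesic of length $\sqrt\mu$. It is the part of $\gamma$, of $\sigma_e$ or of $g^{-1}\gamma$ centred at $\gamma(t_0)$, $\sigma_e(s)$ or $g^{-1}\gamma(t)$ respectively. The label of an edge sends the outer window within $O(\alpha)$ of the inner one. So the label of a path of length $O(\log\mu)$ sends its last window within $O(\alpha\log\mu)=o(\sqrt\mu)$ of its first window.

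A non-trivial reduced path between outer vertices has a label of the form
\begin{equation}\label{label}
g_1^{-1}\,z^{i_1-i_1'}\,(g_1'g_2^{-1})\,z^{i_2-i_2'}\cdots(g_{p-1}'g_p^{-1})\,z^{i_p-i_p'}\,g_p' .
\end{equation}
Distinct edges at an inner vertex have distinct values of $i$, so $0<|i_j-i_j'|<k$. Distinct edges at a vertex $(e,s)$ come from distinct intervals, so $g_j'g_{j+1}^{-1}$ sends an edge of the period to another one. We draw two consequences.

(a) \emph{No non-trivial reduced path of length $O(\log\mu)$ starts and ends at leaves.} Let $f$ be its label, and $a,b$ the representatives attached to its ends. The first window is $o(\sqrt\mu)$-close to both $Z_a$ and $fZ_b$. Hence these sheets have the same index: $a=b$ and $f\in\Stab(a)$. By \eqref{label} we get a relation $z^{i_1-i_1'}\cdots z^{i_p-i_p'}(g_p'f^{-1}g_1^{-1})=1$, which contradicts Lemma~\ref{alg}(ii).

(b) \emph{Two loops of length $O(\log\mu)$ at a vertex $(e,s)$ commute in $\pi_1(\Theta)$.} The squares of their labels move both ends of the window by $o(\sqrt\mu)$. So they commute, by Theorem~\ref{sc}(v). If the loops did not commute, the commutator of their squares would reduce to a non-trivial loop with trivial label. This again contradicts Lemma~\ref{alg}(ii).

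\emph{Counting.} Add a loop at each leaf. By (a) and (b), the new graph has no connected subgraph of radius $O(\log\mu)$ and rank at least two. Apply Lemma~\ref{moore} with $\varepsilon=1/1000r$. If $l\leq k\tau/\eta$ is the number of leaves, we obtain
\[
(1-o(1))\frac{k\tau}\eta+l\leq(1+\varepsilon)\Big(\frac{\tau+\Lambda}\eta+3r+l\Big).
\]
Hence $k\tau\leq\tau+\Lambda+3\varepsilon k\tau$. Together with \eqref{upper}, this forces $k=2$. It then gives $\Lambda\geq(1-6\varepsilon)\tau$ and $\sum(m_e-2)|e|\leq13\varepsilon\tau<\tau/4r$. The longest edge crossed has length at least $\Lambda/3r\geq\tau/4r$, so its multiplicity is $2$.
\end{proof}

\subsection{Adjoining a root}

\begin{prop}\label{adjoin}
Let $h=z^k$ be as in Lemma~\ref{alg}(ii). The block generating $W$ can be replaced by a block of the same length generating $\langle W,z\rangle$, in such a way that the system remains an extension of $\cV$.
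\end{prop}

\begin{proof}
Assume first that the loop of $h$ crosses some edge exactly once. Collapsing the other edges gives $W=A*\langle h\rangle$. After Nielsen moves $h$ is thus a free letter. By Lemma~\ref{alg}(ii), replacing it by $z$ is a power map in $B$, and we are done.

Otherwise $k=2$. We will replace the block by one generating a subgroup $W'$, and $z$ by an element $z'$, so that
\begin{itemize}
\item $\langle W',z'\rangle=\langle W,z\rangle$,
\item $z'^2$ is a hyperbolic element of $W'$ and not a proper power in $W'$,
\item $[z']\leq\tau-\mu/C$, where $\tau=[z]^\infty$.
\end{itemize}
This can be done only finitely many times, so we end up in the first case.

Let $e$ be the edge given by Proposition~\ref{count}. By Lemma~\ref{fold}(ii), $|e|\geq\tau/4r\geq\mu/C$. Collapse the other orbits of edges of $S$. After Nielsen moves, the block is compatible with the resulting free splitting of $W$. In this splitting a period of $h$ consists of two edges $e_1=[a_0,a_1]$ and $e_2=[a_1,ha_0]$. Parametrize the axis $\gamma$ of $z$ so that the midpoints $m$ of $\sigma_{e_1}$ and $m'$ of $\sigma_{e_2}$ are $O(\alpha)$-close to $\gamma(0)$ and $\gamma(\theta)$. Then
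\[
|e|-O(\alpha)\leq\theta\leq2\tau-|e|+O(\alpha).
\]

\emph{First case: the two crossings have opposite directions.} Then $e_2=ue_1$ with $u\in\Stab(a_1)$, and $h=uv$ with $v\in\Stab(a_0)$. Neither $u$ nor $v$ is trivial. If $W=\Stab(a_1)*\Stab(a_0)$, conjugate the generators of $\Stab(a_0)$ by $z$. Otherwise $W=\Stab(a_1)*\langle t\rangle$ with $a_0=ta_1$, and we replace $t$ by $zt$. As $z$ maps to $\sqrt{uv}$ in $B$, this is a slide (S1) or (S2). The new frame is adapted to $\cV$.

Put $z'=u^{-1}z$. Since $u\in W'$, we have $\langle W',z'\rangle=\langle W,z\rangle$. By \eqref{slide}, $z'^2=u^{-1}\cdot zvz^{-1}$. By Lemma~\ref{fold}, $W'$ is the free product of the new factors, so this element is hyperbolic and not a proper power. Finally
\[
[z']\leq|zm-um|=|zm-m'|\leq|\tau-\theta|+O(\alpha)\leq\tau-|e|+O(\alpha).
\]

\emph{Second case: the two crossings have the same direction.} Then $e_2=te_1$ with $ta_0=a_1$, $W=A*\langle t\rangle$ with $A=\Stab(a_0)$, and $h=t^2u$ with $u\in A$. We have $u\neq1$, as $h$ is not a proper power. We use the notation of Lemma~\ref{klein}. For every $j$ we may replace $t$ by $t_j$, and take $W'=A*\langle t_j\rangle$ and $z'=z_j$. The first two requirements hold, because $z_j=t_js$ and $z_j^2=t_j^2u$. It remains to choose $j$.

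We have $z_{-1}=z^{-1}tz$ and $z_1=t^{-1}h$. So $[z_{-1}]\leq\theta+O(\alpha)$ and $[z_1]\leq2\tau-\theta+O(\alpha)$. One of them is suitable if $|\theta-\tau|\geq|e|/1000$. If not, $s=t^{-1}z$ is non-trivial and moves both points $\gamma(\pm|e|/4)$ by at most $|e|/1000+O(\alpha)$. Lemma~\ref{geom}(iii) then provides $j$ with $[z_j]\leq\tau-|e|/4$.
\end{proof}

\subsection{An induction lemma}

\begin{lemm}\label{overlap}
Let $\mu^2\leq M\leq\mu^d$. Let $\cW$ be an extension of $\cV$ whose trees have all their edges of length $O(M)$. Either $\cW$ is $(M^5,M^5)$-settled after Nielsen moves, or the subgroup of one of its blocks contains an element $h=z^k$ as in Lemma~\ref{alg}(ii).
\end{lemm}

\begin{proof}
For a block with subgroup $W$, let $Z_W$ be the union of the $Z_a$ and the $\sigma_e$. It is $O(\alpha)$-quasi-convex, and $Z_W/W$ has diameter $O(M)$. Using a maximal tree of $S/W$ and the action of the vertex groups on their sheets, we can change the block by Nielsen moves so that its entries move a point of $Z_W$ by $O(M)$. If $\cW$ is not $(M^5,M^5)$-settled, there is therefore a geodesic $J$ of length $M^4$ which is $O(\alpha)$-close to two sets $Z_W$ and $gZ_{W'}$ with distinct indices.

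The geodesic $J$ carries two subdivisions into intervals. Each subsegment of length $3\rho$ contains a thick point. So we can choose at least $M^4/C\mu$ subsegments $J_i$, pairwise at distance at least $\mu$, with the following properties. The length of $J_i$ is a large constant times $\alpha$, it is $O(\alpha)$-close to a thick point, and it lies in a single interval of each subdivision.

In the first subdivision $J_i$ follows $g_iQ_i$, where $g_i\in W$ and $Q_i$ is the segment or the sheet of a representative. In the second it follows $gg_i'Q_i'$, where $g_i'\in W'$. If $Q_i$ and $Q_i'$ were both sheets, then $g_iQ_i$ and $gg_i'Q_i'$ would have the same index. The two blocks would coincide and $g$ would lie in $W$, which is excluded.

The \emph{type} of $i$ records $Q_i$ and $Q_i'$ and, for those which are segments, the direction and the position of $J_i$ along them, up to $1$. There are $O(M^2)$ types. Hence more than $M^{1.4}$ indices share one type. By symmetry we may assume that $Q_i=\sigma_e$ for them. Put $f_i=g_i^{-1}gg_i'$. If $Q_i'$ is a segment, the elements $f_if_j^{-1}$ move the ends of $g_j^{-1}J_j$ by $O(\alpha)$. By Lemma~\ref{geom}(ii) the $f_i$ take only $O(M)$ values, so two of them are equal. If $Q_i'$ is a sheet, all the sheets $f_iQ_i'$ are close to $g_j^{-1}J_j$, so they have the same index. Multiplying the $g_i'$ by elements of the vertex group, we can then make the $f_i$ equal.

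In both cases we obtain $i\neq j$ such that
\[
h_1:=g_jg_i^{-1}=g\,(g_j'g_i'^{-1})\,g^{-1}.
\]
The element $h_1\in W$ sends an edge of a reduced path to another edge of this path, with the same direction. So it is hyperbolic, and $[h_1]\leq M^4+O(\alpha)$. By Lemma~\ref{alg}(i), the two blocks coincide and some element of $gW$ commutes with $h_1$. As $g\notin W$, a generator $z$ of the centralizer of $h_1$ in $G$ is not in $W$. Take for $h=z^k$ a generator of $\langle z\rangle\cap W$.
\end{proof}

\begin{prop}\label{settle}
Let $\mu^2\leq M\leq\mu^d$. If $\cV$ has an extension of size at most $M$, it has an $(M^5,M^5)$-settled extension of the same complexity.
\end{prop}

\begin{proof}
We apply Lemma~\ref{overlap} and Proposition~\ref{adjoin} alternately. We must check that the edges keep length $O(M)$ and that the process stops.

Let $U$ be a block of the given extension, with $m$ entries moving a point $x$ by at most $M$. Let $W\supset\langle U\rangle$ be the subgroup of the corresponding block at some time of the process, and $e$ an edge of its tree $S$. Collapse the other orbits of edges. The vertex groups of this splitting are generated by fewer than $m$ elements, whereas $\langle U\rangle$ maps onto a subgroup $(\Z/n\Z)^m$ of the abelianization of $B$. So $\langle U\rangle$ fixes no vertex. By \cite[I.6.5]{Ser77}, an entry of $U$ or a product of two entries is hyperbolic in the splitting. Its axis in $S$ crosses the orbit of $e$, and it moves $x$ by at most $2M$. Hence $|e|=O(M)$ and $d(x,Z_W)=O(M)$.

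Consequently, unless $S$ is a point (in which case the block never changes), $W$ is generated by elements that move $x$ by $O(M)$. As the action is proper, there are finitely many such subgroups. Each use of Proposition~\ref{adjoin} strictly increases one of them, so the process stops.
\end{proof}

\begin{lemm}[Induction lemma]\label{induction}
Under the assumptions of this section, there are a number $\alpha'\in[\mu^{10},\mu^{5d}]$ and an $(\alpha',\alpha')$-settled extension $\cW$ of $\cV$ which either is full or satisfies $\sys\cW\geq\alpha'^4$.
\end{lemm}

\begin{proof}
Put $M_0=\mu^2$ and $M_{i+1}=M_i^{21}$. By Lemma~\ref{small}, $\cV$ has an extension of size at most $M_0$. Let $c_i$ be the largest complexity of an extension of size at most $M_i$. This sequence is non-decreasing, so $c_i=c_{i+1}$ for some $i<2r$. Put $\alpha'=M_i^5$. By Proposition~\ref{settle}, there is an $(\alpha',\alpha')$-settled extension $\cW$ of complexity $c_i$. Suppose that it is not full and that $\sys\cW<M_i^{20}$. Then Lemma~\ref{small} gives an extension of $\cW$ of size at most $M_{i+1}$. It is an extension of $\cV$ of complexity larger than $c_{i+1}$, a contradiction.
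\end{proof}

\section{Proof of the main theorem}\label{s5}

By Section~\ref{s1}, the main theorem can be stated as follows.

\begin{theo}\label{main}
Let $r\geq2$. There is an integer $n_0$ such that, for every odd $n\geq n_0$, all bases of $\burn n$ are equivalent.
\end{theo}

\begin{proof}
We show that the class $\mathfrak B$ contains $(x_1,\dots,x_r)$. Consider the following hypothesis.
\begin{itemize}
\item[$(*_\alpha)$] Some stage of parameter at most $\alpha$ carries an $(\alpha,\alpha)$-settled system $\cV$, not full, with $\sys\cV\geq\alpha^4$.
\end{itemize}

\paragraph{Initialization.}
Let $\alpha_1=\max\{\rho_0,\mu_0\}$ and give the edges of $X_0$ the length $\ell_0=\alpha_1^4$. The empty system satisfies $(*_{\alpha_1})$.

\paragraph{Induction.}
Assume $(*_\alpha)$ with $\alpha\geq\alpha_1$. Repeat the step of parameter $\rho=10\alpha^4$. By Proposition~\ref{persist}, the images of $\cV$ are $(\alpha_0,2\rho)$-settled and their systoles tend to $0$. Stop at the last stage where the systole $\mu$ is at least $\alpha^4=\rho/10$. By Proposition~\ref{persist}(iii), $\mu\leq e^\rho$. The assumptions of Section~\ref{s4} hold at this stage. We are in situation (I) if no step was performed, and in situation (II) otherwise. The Induction lemma gives a system of larger complexity which is $(\alpha',\alpha')$-settled, with $\alpha'\leq\exp(50d\alpha^4)$. It is either full or satisfies $(*_{\alpha'})$.

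We reach a full system after at most $2r-1$ rounds. All the numbers $\alpha$, $\rho$ and $\mu$ that occur are thus bounded in terms of $r$ alone, whatever the class $\mathfrak B$ and the number of steps. So all the conditions on $n$, including the one used below, hold for $n\geq n_0(r)$.

\paragraph{The frame generates the stage.}
We now have a stage $(G,X)$ and a frame which forms an $(\alpha',\alpha')$-settled system. Let $W$ be the subgroup that it generates, and $x$ its base point. By Lemma~\ref{fold}, $W$ is a non-trivial free product. We claim that $W=G$.

Let $o\in X$ be the image of the origin of $X_0$. The generators $x_i$ move it by at most $\ell_0$. By induction on the steps, every point of $X$ is within $\ell_0+2\alpha'$ of the orbit of $o$. Hence $G$ is generated by elements that move $x$ by at most $\rho'=3\ell_0+4\alpha'$. Let $g$ be one of them, and repeat the step of parameter $\rho'$. Since $W$ maps onto $B$, Lemma~\ref{ball} shows that the image of $g$ lies in the image of $W$ at some stage. Applying Proposition~\ref{persist}(ii) backwards at each step, we get $g\in W$.

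\paragraph{End of the proof.}
So $G$ is a non-trivial free product, generated by a frame. Consider the first step of the construction at which $R$ is non-empty. Either it kills the $n$-th powers of all the $x_i$ and all the $x_ix_j$, or it kills only those of the $x_i$. In the latter case the next step gives finite order to the $x_ix_j$. A group generated by the $x_i$ in which all these elements have finite order fixes a point in every action on a tree \cite[I.6.5]{Ser77}, and is not a free product. Therefore $G$ is either $\free$ or $\langle x_1\mid x_1^n\rangle*\dots*\langle x_r\mid x_r^n\rangle$.

By the theorems of Nielsen and Grushko \cite{LS77}, our frame is Nielsen equivalent to $(x_1,\dots,x_r)$ in the first case, and to some $(x_1^{k_1},\dots,x_r^{k_r})$ with all $k_i$ prime to $n$ in the second. In both cases $(x_1,\dots,x_r)\in\mathfrak B$.
\end{proof}

\begin{thebibliography}{AGM09}

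\bibitem[AGM09]{AGM09} I.~Agol, D.~Groves and J.F.~Manning. Residual finiteness, QCERF and fillings of hyperbolic groups. \emph{Geom. Topol.} 13, 2009.

\bibitem[AO96]{AO96} G.N.~Arzhantseva and A.Yu.~Ol'shanski\u\i. The class of groups all of whose subgroups with lesser number of generators are free is generic. \emph{Math. Notes} 59, 1996.

\bibitem[Ata13]{Ata13} V.S.~Atabekyan. The groups of automorphisms are complete for free Burnside groups of odd exponents $n\geq1003$. \emph{Internat. J. Algebra Comput.} 23, 2013.

\bibitem[CDP90]{CDP90} M.~Coornaert, T.~Delzant and A.~Papadopoulos. \emph{G\'eom\'etrie et th\'eorie des groupes}. Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[CH17]{CH17} R.~Coulon and A.~Hilion. Growth and order of automorphisms of free groups and free Burnside groups. \emph{Geom. Topol.} 21, 2017.

\bibitem[Che05]{Che05} E.A.~Cherepanov. Free semigroup in the group of automorphisms of the free Burnside group. \emph{Comm. Algebra} 33, 2005.

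\bibitem[Cou13]{Cou13} R.~Coulon. Outer automorphisms of free Burnside groups. \emph{Comment. Math. Helv.} 88, 2013.

\bibitem[Cou14]{Cou14} R.~Coulon. On the geometry of Burnside quotients of torsion free hyperbolic groups. \emph{Internat. J. Algebra Comput.} 24, 2014. See also arXiv:1302.6933.

\bibitem[Cou16]{Cou16} R.~Coulon. Partial periodic quotients of groups acting on a hyperbolic space. \emph{Ann. Inst. Fourier} 66, 2016.

\bibitem[CS21]{CS21} R.~Coulon and Z.~Sela. Equations in Burnside groups. arXiv:2112.07409.

\bibitem[DG08]{DG08} T.~Delzant and M.~Gromov. Courbure m\'esoscopique et th\'eorie de la toute petite simplification. \emph{J. Topol.} 1, 2008.

\bibitem[DH91]{DH91} A.J.~Duncan and J.~Howie. The genus problem for one-relator products of locally indicable groups. \emph{Math. Z.} 208, 1991.

\bibitem[FR40]{FR40} D.I.~Fouxe-Rabinovitch. \"Uber die Automorphismengruppen der freien Produkte I, II. \emph{Mat. Sbornik} 8, 1940 and 9, 1941.

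\bibitem[GLP94]{GLP94} D.~Gaboriau, G.~Levitt and F.~Paulin. Pseudogroups of isometries of $\mathbf R$ and Rips' theorem on free actions on $\mathbf R$-trees. \emph{Israel J. Math.} 87, 1994.

\bibitem[Kor02]{Kor02} M.~Korkmaz. Mapping class groups of nonorientable surfaces. \emph{Geom. Dedicata} 89, 2002.

\bibitem[Kou]{Kou} E.I.~Khukhro and V.D.~Mazurov, editors. \emph{Unsolved problems in group theory. The Kourovka Notebook}.

\bibitem[KW04]{KW04} I.~Kapovich and R.~Weidmann. Freely indecomposable groups acting on hyperbolic spaces. \emph{Internat. J. Algebra Comput.} 14, 2004.

\bibitem[LS77]{LS77} R.C.~Lyndon and P.E.~Schupp. \emph{Combinatorial group theory}. Springer, 1977.

\bibitem[NA68]{NA68} P.S.~Novikov and S.I.~Adian. Infinite periodic groups I, II, III. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 32, 1968.

\bibitem[Nie24]{Nie24} J.~Nielsen. Die Isomorphismengruppe der freien Gruppen. \emph{Math. Ann.} 91, 1924.

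\bibitem[Ser77]{Ser77} J.-P.~Serre. \emph{Arbres, amalgames, $\mathrm{SL}_2$}. Ast\'erisque 46, 1977.

\end{thebibliography}

\end{document}
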